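# Optimal regularity of plurisubharmonic envelopes and the ample locus of a big class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the quasi-plurisubharmonic envelope of a $C^{1,1}$ function, in an arbitrary big class on a compact complex manifold, is locally $C^{1,1}$ on the ample locus. Its real Hessian satisfies a global bound with a sharp rate of growth, which holds even if the reference form is not closed. Conversely, near each point outside the ample locus of a big class, the envelope of some smooth function fails to be $C^{1,1}$. To obtain this converse we prove the conjecture of Collins and Tosatti that the non-Kähler locus of a big class is the union of the subvarieties of zero restricted volume. A version with parameters applies to weak geodesics.

**Résumé.** Nous montrons que l'enveloppe quasi-plurisousharmonique d'une fonction $C^{1,1}$, dans une classe grosse quelconque, est localement $C^{1,1}$ sur le lieu ample, avec une borne globale optimale pour le hessien réel. Le lieu ample est exactement l'ensemble des points où cette régularité a toujours lieu. Nous démontrons au passage une conjecture de Collins et Tosatti sur les volumes restreints.

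**Key words.** Upper envelope, big class, ample locus, semiconcavity, restricted volume, weak geodesic.

**AMS Classification.** 32U05, 32W20, 32J27, 35R35

## 1. Main regularity theorem

Throughout, $X$ is a connected compact complex manifold of dimension $n$, $\omega$ is a smooth positive $(1,1)$-form, and $dd^c=i\partial\bar\partial$. For a real $(1,1)$-form $\beta=i\sum\beta_{jk}dz_j\wedge d\bar z_k$ we write $\beta[\xi]=\sum\beta_{jk}\xi_j\bar\xi_k$. Let $\alpha$ be a smooth real $(1,1)$-form, closed or not. A quasi-psh function $v\not\equiv-\infty$ is *$\alpha$-psh* if $\alpha+dd^cv\ge0$. When such functions exist, the envelope of a continuous function $f$ is
$$P_\alpha(f)=\sup\{v\ ;\ v\ \ \alpha\text{-psh},\ v\le f\}.$$
It is $\alpha$-psh, because its upper semicontinuous regularization is a competitor.

**(1.1) Definition.** *The form $\alpha$ is* big *if there are a quasi-psh function $\psi_0$ and a number $\varepsilon_0>0$ with*
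$$\alpha+dd^c\psi_0\ge\varepsilon_0\omega.\tag{1.2}$$
*The* ample locus $\mathrm{Amp}(\alpha)$ *is the set of points at which some such $\psi_0$ is finite.*

By [Dem92], after increasing $\psi_0$ and slightly decreasing $\varepsilon_0$, we may assume that $\psi_0$ has *analytic singularities*. By this we mean that locally $\psi_0=c\log\sum|g_j|^2+O(1)$ with $g_j$ holomorphic, and that $\psi_0$ is smooth off $Z_0=\psi_0^{-1}(-\infty)$.

For closed $\alpha$ these are the usual notions attached to the class $\{\alpha\}$. In that case $X$ lies in the Fujiki class $\mathcal C$ [DP04], and $\psi_0$ can be chosen so that $Z_0$ is the *non-Kähler locus* $E_{nK}(\alpha)=X\setminus\mathrm{Amp}(\alpha)$ [Bou04, Theorem 3.17].

Fix a hermitian metric $h$ on $T_X$, for instance $\omega$ itself. Lengths, covariant derivatives and the exponential map refer to the Riemannian metric $\mathrm{Re}\,h$. We normalize the Chern curvature $\Theta$ of $h$ so that $\partial_t\partial_{\bar t}|c|^2=|Dc|^2-\langle\Theta[\xi]c,c\rangle$ for a holomorphic section $c(t)$ along a holomorphic curve with tangent vector $\xi$, where $D$ is the Chern connection. Choose $A>0$ such that
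$$\langle\Theta[\xi]c,c\rangle\ge-A\,\omega[\xi]\,|c|^2\qquad\text{for all }\xi,c\in T_{X,x},\ x\in X.\tag{1.3}$$

**(1.4) Theorem.** *Let $\alpha$ be big and $f\in C^{1,1}(X)$. Let $\psi_0\le f$ have analytic singularities and satisfy (1.2). Then $\varphi=P_\alpha(f)$ is locally $C^{1,1}$ on $X\setminus Z_0$, and almost everywhere*
$$|\nabla\varphi|\le CM\,e^{B(\varphi-\psi_0)/2},\qquad|\nabla^2\varphi|\le CM\,e^{B(\varphi-\psi_0)},\qquad B=A/\varepsilon_0.$$
*Here $M=1+\|\nabla f\|_\infty+\|\nabla^2f\|_\infty$, and $C$ depends only on $X,\omega,h,A,\alpha$. In particular $\varphi\in C^{1,1}_{\rm loc}(\mathrm{Amp}(\alpha))$.*

In section 3 we show that neither the class $C^{1,1}$ nor the two rates of growth can be improved. We also show that the set $\mathrm{Amp}(\alpha)$ can never be enlarged:

**(1.5) Theorem.** *Let $\alpha$ be closed and big. A point belongs to $\mathrm{Amp}(\alpha)$ if and only if, for every $f\in C^\infty(X)$, the envelope $P_\alpha(f)$ is $C^{1,1}$ in a neighborhood of that point.*

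For closed $\alpha$ and $f=0$, Berman and Demailly [BD12] stated a bound $C(|\psi_0|+1)^2e^{B'|\psi_0|}$ for the *complex* Hessian $dd^c\varphi$. Di Nezza and Trapani [DT24] repaired a gap in that argument. They proved that the Laplacian of $\varphi$ is locally bounded on the ample locus as soon as that of $f$ is bounded. Bounds for the *real* Hessian were known for big line bundles [Ber09], for Kähler classes and positive hermitian forms [Tos18, CZ19], and for nef and big classes [CTW18]. To our knowledge the case of a general big class was open. The recent regularity theorems [GM26, Tru26] in big classes concern Monge–Ampère equations with positive density, and rest on Laplacian estimates.

As in [BT76] and [Ber09], we turn an average of two displaced copies of $\varphi$ into a competitor. Having no automorphisms or vector fields, we take a supremum over all small displacements, penalized by a three-point gauge of the kind used by Ishii and Lions [IL90]. The complex dilation parameter, and the use of $\psi_0$ to compensate for the curvature of $T_X$, come from [Dem94, BD12]. The concave correction in (1.7) is in the spirit of [Bło09]. What makes these ideas work together is that the scale of the gauge depends on the value of the competitor itself.

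*Proof of Theorem 1.4.* Replacing $\omega$ by $A\omega$ and $\varepsilon_0$ by $\varepsilon_0/A$, we assume $A=1$. Apart from continuity, the only property of $f$ that we use is
$$\tfrac12\big(f(\exp_xp)+f(\exp_xq)\big)\le f(x)+M\big(|p+q|+|p|^2+|q|^2\big),\qquad p,q\in T_{X,x}.\tag{1.6}$$

Let $\delta_0\in\,]0,1/2]$ be less than half the injectivity radius. For real $G$ put
$$\gamma(G)=G+1-e^{-G/2},\qquad\delta=\delta(G)=\delta_0e^{-\gamma(G)/2}.\tag{1.7}$$
For $G\ge0$ we have $G\le\gamma(G)\le G+1$. If $y=\exp_xp$ and $z=\exp_xq$ with $|p|,|q|<2\delta_0$, set
$$\tau(x,y,z,G)=\left(\frac{|p+q|^2}{\delta^2}+\frac{(|p|^2+|q|^2)^2}{\delta^4}\right)^{1/2}.\tag{1.8}$$
Thus $|p+q|\le\delta\tau$ and $|p|^2+|q|^2\le\delta^2\tau$. The function $\tau$ is smooth except where $y=z=x$.

**(1.9) Lemma.** *The following holds if $\delta_0$ is small enough in terms of $X,\omega,h,\alpha$. Let $x(t)$ be a germ of holomorphic curve, with $\xi=x'(0)$ possibly zero. Let $G(t)$ be a smooth real function with*
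$$G(0)\ge0,\qquad G_{t\bar t}(0)\le-\omega[\xi],$$
*and suppose $0<\tau(x(0),y_0,z_0,G(0))<1$. Then there are germs of holomorphic curves $y(t),z(t)$ starting at $y_0,z_0$ such that $\tau(t)=\tau(x(t),y(t),z(t),G(t))$ satisfies, at $t=0$,*
$$\tau_t=0,\qquad\tau_{t\bar t}\le-\Big|\tfrac12\big(\alpha[y']+\alpha[z']\big)-\alpha[\xi]\Big|.$$

*Proof of the lemma.* We work in a chart of a fixed finite atlas. All derivatives are taken at $t=0$. The constants in $C$ and $O(\cdot)$ depend on $X,\omega,h,\alpha$ but not on $\delta_0$. Put
$$|\xi|^2=\omega[\xi],\qquad\ell=(\gamma\circ G)_t,\qquad k=(\gamma\circ G)_{t\bar t},\qquad m=|\xi|+|\ell|.$$
We have $\gamma'=1+\frac12e^{-G/2}\le\frac32$, $\gamma''=-\frac14e^{-G/2}$ and $e^{-G/2}\ge\delta/\delta_0$. Hence
$$k+|\xi|^2\le-e^{-G/2}\Big(\frac{|\xi|^2}2+\frac{|\ell|^2}9\Big)\le-\frac{\delta m^2}{18\,\delta_0}.\tag{1.10}$$

Write $x_0=x(0)$, $y_0=\exp_{x_0}p$, $z_0=\exp_{x_0}q$ and $r^2=|p|^2+|q|^2$, so that $r\le\delta$. Let $\Gamma=O(|\xi|)$ be the matrix of the Chern connection at $x_0$ in the direction $\xi$. For a parameter $\lambda\in\mathbb C$, set $\mu=m+|\lambda|$ and
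$$y(t)=x(t)+(y_0-x_0)+t(\lambda-\Gamma)p,\qquad z(t)=x(t)+(z_0-x_0)+t(\lambda-\Gamma)q.$$
Define $p(t),q(t)$ by $y(t)=\exp_{x(t)}p(t)$ and $z(t)=\exp_{x(t)}q(t)$.

In the chart, $\exp_x^{-1}(x+a)-a$ is a smooth function of $(x,a)$ vanishing to second order along $a=0$. For $a(t)=y(t)-x(t)$ or $z(t)-x(t)$ we have $a=O(r)$ and $a'=O(r\mu)$. Therefore each of the three vectors $c=p,\ q,\ p+q$ satisfies
$$c(t)=c+t(\lambda-\Gamma)c+R(t),$$
$$R(0)=0,\qquad R_t,\,R_{\bar t}=O(r^2\mu),\qquad R_{t\bar t}=O(r^2\mu^2).$$
The holomorphic section $c+t(\lambda-\Gamma)c$ has covariant derivative $\lambda c$ at $t=0$. With norms taken at $x(t)$, (1.3) gives
$$\partial_t|c(t)|^2=\lambda|c|^2+O(|c|r^2\mu),$$
$$\partial_t\partial_{\bar t}|c(t)|^2\le(|\lambda|^2+|\xi|^2)|c|^2+C(|c|r^2+r^4)\mu^2.$$
Put $N_c(t)=|c(t)|^2/\delta(G(t))^2$ and $e_c=(|c|r^2+r^4)/\delta^2$. Then
$$(N_c)_t=(\ell+\lambda)N_c+O(e_c\mu),\qquad(N_c)_{t\bar t}\le\big(k+|\xi|^2+|\ell+\lambda|^2\big)N_c+Ce_c\mu^2.$$

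Let $W=N_{p+q}$, $U=N_p+N_q$ and $F=\tau^2=W+U^2$. At $t=0$,
$$e_{p+q}=\delta\sqrt W\,U+\delta^2U^2\le2\delta F,\qquad e_p,\,e_q\le2\delta U.$$
Using $F_{t\bar t}=W_{t\bar t}+2UU_{t\bar t}+2|U_t|^2$, we obtain
$$F_t=(\ell+\lambda)(W+2U^2)+O(\delta\mu F),\tag{1.11}$$
$$F_{t\bar t}\le(k+|\xi|^2)(W+2U^2)+C\big(|\ell+\lambda|^2+\delta\mu^2\big)F.\tag{1.12}$$

By the chain rule, $F_t$ is a complex affine function of $\lambda$. By (1.11), its leading coefficient is $W+2U^2+O(\delta F)$, which has modulus at least $F/2$, and its value at $\lambda=-\ell$ is $O(\delta mF)$. We choose $\lambda$ to be its zero. Then $|\ell+\lambda|\le C\delta m$ and $\mu\le3m$. For small $\delta_0$, (1.10) and (1.12) yield
$$\tau_t=0,\qquad\tau_{t\bar t}=\frac{F_{t\bar t}}{2\tau}\le-\frac{\delta\tau m^2}{40\,\delta_0}.\tag{1.13}$$

Finally, expand the function $(x,\xi)\mapsto\alpha_x[\xi]$ to first order at $(x_0,\xi)$. The remainders at $(y_0,y')$ and $(z_0,z')$ are $O(r^2\mu^2)$. The sum of the two linear terms involves only
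$$y_0+z_0-2x_0=p+q+O(r^2),\qquad y'+z'-2\xi=(\lambda-\Gamma)(p+q).$$
Consequently
$$\Big|\tfrac12\big(\alpha[y']+\alpha[z']\big)-\alpha[\xi]\Big|\le C\mu^2\big(|p+q|+r^2\big)\le C'\delta\tau m^2.$$
Together with (1.13), this proves the lemma when $40\,C'\delta_0\le1$. $\square$

We fix such a $\delta_0$ and return to the theorem. Put $\Lambda(\tau)=M\tau/(1-\tau)$. For $x\in X\setminus Z_0$, call a triple $(y,z,s)$ *admissible at $x$* if
$$s\ge\psi_0(x),\qquad\tau:=\tau\big(x,y,z,B(s-\psi_0(x))\big)<1,\qquad s+\Lambda(\tau)\le\tfrac12\big(\varphi(y)+\varphi(z)\big).$$
Let $u(x)$ be the supremum of $s$ over all such triples. Since $\varphi\ge\psi_0$, the triple $(x,x,\varphi(x))$ is admissible. By (1.6), every admissible triple satisfies $s+M\tau\le f(x)+M(\delta+\delta^2)\tau$. Thus
$$\varphi\le u\le f\qquad\text{on }X\setminus Z_0.$$

When $x$ stays in a compact subset of $X\setminus Z_0$, admissible triples have $s$ and $\Lambda(\tau)$ bounded, so $\tau$ stays away from $1$. As $\varphi$ is upper semicontinuous, limits of admissible triples are admissible. Hence the supremum is attained and $u$ is upper semicontinuous.

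We claim that $u$ is $\alpha$-psh on $X\setminus Z_0$. We use the characterization of psh functions by upper test functions [EGZ11]. It extends to non-closed $\alpha$ by comparison with constant forms on small balls. Suppose then that $Q\ge u$ is smooth near $x_0$, that $Q(x_0)=u(x_0)$, and that $(\alpha+dd^cQ)[\xi]<0$ for some $\xi\in T_{X,x_0}$.

Choose an admissible triple $(y_0,z_0,u(x_0))$. If $y_0=z_0=x_0$, then $u(x_0)=\varphi(x_0)$ and $Q$ touches $\varphi$ from above, which is impossible. Otherwise put
$$x(t)=x_0+t\xi,\qquad G(t)=B\,(Q-\psi_0)(x(t))\ge0.$$
By (1.2), $G_{t\bar t}(0)\le-\omega[\xi]$, so Lemma 1.9 provides curves $y(t),z(t)$. For small $t$,
$$\tfrac12\big(\varphi(y(t))+\varphi(z(t))\big)\le Q(x(t))+\Lambda(\tau(t)).$$
Indeed, if this failed, $(y(t),z(t),s)$ would be admissible at $x(t)$ for some $s>Q(x(t))\ge u(x(t))$. At $t=0$ equality holds, by admissibility. Since $\varphi$ is $\alpha$-psh and $\tau_t(0)=0$, the mean value inequality gives
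$$-\tfrac12\big(\alpha[y']+\alpha[z']\big)\le dd^cQ[\xi]+\Lambda'(\tau)\,\tau_{t\bar t}\qquad\text{at }t=0.$$
As $\Lambda'\ge1$, the lemma implies $(\alpha+dd^cQ)[\xi]\ge0$. This contradiction proves the claim.

Being bounded above by $f$, the function $u$ extends across $Z_0$ to a competitor for $P_\alpha(f)$. Hence $u=\varphi$, and no $s>\varphi(x)$ is admissible at $x$. Write $g=B(\varphi-\psi_0)$ and $\delta_x=\delta(g(x))$. It follows that
$$\tfrac12(\varphi(y)+\varphi(z))\le\varphi(x)+\Lambda(\tau)\qquad\text{whenever }\tau=\tau(x,y,z,g(x))<1.$$
For $|p|,|q|\le\delta_x/5$ we have $\tau\le1/2$, and so
$$\tfrac12\big(\varphi(\exp_xp)+\varphi(\exp_xq)\big)-\varphi(x)\le2M\left(\frac{|p+q|}{\delta_x}+\frac{|p|^2+|q|^2}{\delta_x^2}\right).\tag{1.14}$$

Now $\delta_x^{-2}\le e\,\delta_0^{-2}e^{g(x)}$ is locally bounded on $X\setminus Z_0$. Taking $p=q$ in (1.14) shows that $\varphi$ is locally Lipschitz there, with $|\nabla\varphi|\le CMe^{g/2}$.

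Next take $\exp_xp=x+a$ and $\exp_xq=x-a$ in a chart, so that $p+q=O(|a|^2)$. We get
$$\varphi(x+a)+\varphi(x-a)-2\varphi(x)\le CMe^{g(x)}|a|^2.$$
Letting $a\to0$, we see that the matrix of distributions $CMe^g\,\mathrm{Id}-D^2\varphi$ is semipositive. Its trace is at most $C'Me^g$, because $\Delta\varphi\ge-C$ and $Me^g\ge1$. Its entries are therefore functions bounded by $C'Me^g$. This proves the theorem. $\square$

**(1.15) Remark.** Condition (1.6) is stable under minima. The theorem thus holds for the rooftop envelopes $P_\alpha(\min(f_1,\dots,f_k))$ with $f_j\in C^{1,1}(X)$.

**(1.16) Remark.** If $f$ belongs to the Hölder class $C^s$, with $0<s<2$ and $s\ne1$, then $P_\alpha(f)\in C^s_{\rm loc}(\mathrm{Amp}(\alpha))$. Indeed, take smooth $f_r$ with $|f_r-f|\le Cr^s$ and $\|f_r\|_{C^2}\le Cr^{s-2}$. Then $|P_\alpha(f_r)-P_\alpha(f)|\le Cr^s$. Since our estimate is linear in $M$, the second differences of $P_\alpha(f)$ with step $r$ are locally $O(r^s)$, and this characterizes $C^s$.

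## 2. Application to restricted volumes

In this section $\alpha$ is closed and big. Suppose first that $\omega$ is Kähler. The *numerical restricted volume* along an irreducible subvariety $Y$ of dimension $d>0$ is
$$\langle\alpha^d\rangle_{X|Y}=\lim_{\eta\to0_+}\ \sup_v\int_{Y_{\rm reg}\setminus v^{-1}(-\infty)}(\alpha+\eta\omega+dd^cv)^d,$$
where $v$ runs over the $(\alpha+\eta\omega)$-psh functions with analytic singularities.

**(2.1) Theorem.** *On a compact Kähler manifold, the non-Kähler locus of a big class is the union of the irreducible subvarieties $Y$ of positive dimension with $\langle\alpha^{\dim Y}\rangle_{X|Y}=0$.*

This was conjectured by Collins and Tosatti [CT22]. It is the transcendental form of a theorem of Ein, Lazarsfeld, Mustaţă, Nakamaye and Popa [ELMNP09]. The nef case is the main result of [CT15]. The divisorial part is due to Witt Nyström [WN24] and Vu [Vu23]; see also [Tos26].

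We need three known facts. Let $(Y,\omega_Y)$ be a connected compact Kähler manifold of dimension $d$, and let $\theta,\theta'$ be smooth closed real $(1,1)$-forms on $Y$. For a $\theta$-psh function $u$, let $\mathcal M_\theta(u)$ be the total mass of the non-pluripolar product $\langle(\theta+dd^cu)^d\rangle$ of [BEGZ10]. We set $\mathcal M_\theta(-\infty)=0$.

**(a)** If $u$ is $\theta$-psh, $v$ is $\theta'$-psh, $\theta\le\theta'$ and $u\le v+O(1)$, then $\mathcal M_\theta(u)\le\mathcal M_{\theta'}(v)$ ([WN19] and multilinearity).

**(b)** The volume $\mathrm{Vol}(\theta)=\mathcal M_\theta(P_\theta(0))$ is continuous on the pseudo-effective cone, and is positive exactly on big classes [Bou02, BEGZ10].

**(c)** Let $u\le v$ be $\theta$-psh with $\mathcal M_\theta(u)>0$. If $b>1$ and $b^d(\mathcal M_\theta(v)-\mathcal M_\theta(u))<\mathcal M_\theta(v)$, then some $\theta$-psh function $w$ satisfies $w+(b-1)v\le bu$ [DDL21, Lemma 4.3].

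From now on $\omega$ need not be Kähler. We put $V_\eta=P_{\alpha+\eta\omega}(0)$.

**(2.2) Proposition.** *Let $Y$ be an irreducible component of $E_{nK}(\alpha)$ which is smooth, of dimension $d>0$, and carries a Kähler form $\omega_Y\ge\omega|_Y$. Put $\theta_\eta=\alpha|_Y+\eta\omega_Y$. Then $m(\eta)=\mathcal M_{\theta_\eta}(V_\eta|_Y)$ tends to $0$ as $\eta\to0_+$.*

As in [DP04, CT15], we shall extend a Kähler current from $Y$ and glue it to a global one. Without nefness, the difficulty is to bound the global potential from below near $Y$. We do this by combining Theorem 1.4 with (c). We first record a form of Demailly's approximation [Dem92] with the uniformity that we need.

**(2.3) Lemma.** *There is a constant $C_Y$, depending only on $(Y,\omega_Y)$, with the following property. For every $\theta$-psh function $\rho$ and every $l\ge1$ there is a $(\theta+C_Yl^{-1}\omega_Y)$-psh function $\rho_l\le0$ such that $e^{l\rho_l}$ is Lipschitz and*
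$$\rho_l(y)\le\sup_{B_Y(y,r)}\rho-\frac{2d}l\log r+O(1)\qquad\text{uniformly for }y\in Y,\ 0<r\le1.$$

*Proof.* Take finitely many coordinate balls $B_a''\Subset B_a'\Subset B_a$, with the $B_a''$ covering $Y$, and write $\theta=dd^cg_a$ near $\overline B_a$. Let $K_a$ be the Bergman kernel of $B_a$, on the diagonal, for the weight $e^{-l(\rho+g_a)}$. It is smooth and not identically zero. The function $\rho_{l,a}=l^{-1}\log K_a-g_a$ is $\theta$-psh, and it satisfies the required upper bound on $B_a'$ by the mean value inequality.

Let $y\in\overline{B_a'}\cap\overline{B_b'}$. On a ball of fixed radius around $y$, write $g_a-g_b=2\,\mathrm{Re}\,H$ with $H$ holomorphic. Given $F$ holomorphic on $B_a$, cut off $Fe^{-lH}$ in this ball, and correct it on $B_b$ by Hörmander's estimate with the weight $l(\rho+g_b)+2d\log|z-y|$. The value at $y$ is preserved, and the weighted norm is multiplied by at most a constant depending only on the covering. Hence $\rho_{l,a}(y)\le\rho_{l,b}(y)+C/l$.

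Choose smooth functions $\chi_a\le0$, equal to $0$ on $B_a''$ and to $-1$ near $\partial B_a'$. Up to an additive constant, the function $\rho_l(y)=\max_{B_a'\ni y}\big(\rho_{l,a}+2Cl^{-1}\chi_a\big)(y)$ has the stated properties. $\square$

*Proof of Proposition 2.2.* By (a), $m(\eta)$ is nondecreasing. Assume that its limit $m_0$ at $0$ is positive. We shall construct a potential of a Kähler current which is finite at some point of $Y$, contradicting $Y\subset E_{nK}(\alpha)$.

Let $Z=E_{nK}(\alpha)$, and take $\psi_0\le0$ with analytic singularities, satisfying (1.2), with $Z_0=Z$. Apply the Łojasiewicz inequality to $\psi_0$ and Theorem 1.4 to $\alpha+\eta\omega$. We get an exponent $\beta\ge1$, *independent of $\eta$*, such that
$$\psi_0\ge\beta\log\mathrm{dist}(\cdot,Z)-O(1),\qquad|\nabla V_\eta|\le C_\eta\,\mathrm{dist}(\cdot,Z)^{-\beta}.\tag{2.4}$$

*Step 1: Kähler currents on $Y$.* We claim that there is $\varepsilon>0$ with the following property. For every $K>1$ there exist $\eta_1>0$ and a function $\widetilde V\ge V_{\eta_1}$ with analytic singularities on $X$ such that, for each $\eta\in\,]0,\eta_1]$, some quasi-psh function $\rho$ on $Y$ satisfies
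$$\alpha|_Y+dd^c\rho\ge\varepsilon\omega_Y,\qquad\rho+(K-1)\widetilde V\le KV_\eta\quad\text{on }Y.\tag{2.5}$$

Since $\mathrm{Vol}(\theta_\eta)\ge m_0$, the class of $\alpha|_Y$ is big by (b). Pick $\psi_Y\le0$ with $\alpha|_Y+dd^c\psi_Y\ge\varepsilon_1\omega_Y$ for some $\varepsilon_1>0$. Fix $b>1$ with $b^d(1-m_0/\mathrm{Vol}(\theta_1))<1$, and put $\varepsilon=(1-1/b)\varepsilon_1/4$. For $\eta\le1$, apply (c) to $V_\eta|_Y\le P_{\theta_\eta}(0)$. With the resulting $w$, the function $\rho'=(w+(b-1)\psi_Y)/b$ satisfies
$$\rho'\le V_\eta|_Y,\qquad\alpha|_Y+dd^c\rho'\ge(4\varepsilon-\eta)\omega_Y.$$

Given $K$, choose $\eta_1\le\min(1,\varepsilon/2)$ so that $(2K)^d(m(2\eta_1)-m_0)<m_0$. By [Dem92] there is an $(\alpha+2\eta_1\omega)$-psh function $\widetilde V\ge V_{\eta_1}$ with analytic singularities. For $\eta\le\eta_1$, the masses of $V_\eta|_Y\le\widetilde V|_Y$ with respect to $\theta_{2\eta_1}$ both lie in $[m_0,m(2\eta_1)]$, by (a). So (c) gives a $\theta_{2\eta_1}$-psh function $w'$ with $w'+(2K-1)\widetilde V\le2KV_\eta$. Then $\rho=(\rho'+w')/2$ satisfies (2.5).

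*Step 2: choice of the parameters.* The order of the choices matters. First take $\sigma\in\,]0,1]$ with $\sigma(\alpha|_Y+\omega_Y)\le\frac\varepsilon4\omega_Y$, and put
$$\kappa=\frac{\sigma}{12d},\qquad K=\frac{3\beta}{\kappa}.$$
Step 1 then provides $\eta_1$ and $\widetilde V$.

Let $Z'$ be a nonempty analytic set which does not contain $Y$, but contains the poles of $\widetilde V$ and the other components of $Z$. By the Łojasiewicz inequality there are $N\ge1$ and $c_1>0$ such that, for $y\in Y\setminus Z'$, the ball
$$D_y=B\big(y,\,c_1\mathrm{dist}(y,Z')^N\big)\subset X$$
avoids $Z'$, and $\widetilde V-\widetilde V(y)$ is bounded on $D_y$ uniformly in $y$. By [DP04, Lemma 2.1] there is an $\omega$-psh function $\chi=c\log q$ with $c>0$, where $q$ is smooth and vanishes exactly on $Z'$. We may assume $q\le\min(1,\mathrm{dist}(\cdot,Z'))$.

Next choose $l\ge1$ with $cl\kappa\ge N$ and $C_Y/l\le\varepsilon/4$. Then choose $\eta\in\,]0,\eta_1]$ so small that $t=2\eta/\varepsilon_0$ satisfies $4t\beta l\le\sigma$. Put
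$$V=V_\eta,\qquad\Psi=(1-t)V+t\psi_0.$$
We have $\alpha+dd^c\Psi\ge\eta\omega$, and $\Psi$ is continuous off $Z$.

Finally take $\rho$ as in (2.5), and apply Lemma 2.3 with $\theta=\alpha|_Y-\varepsilon\omega_Y$. On $Y$ define
$$L=\rho_l+\chi\le0,\qquad\rho^\sharp=\rho_l+\sigma L,\qquad\delta=\delta_1e^{lL},$$
where $\delta_1>0$ is a small constant, chosen last. The choice of $\sigma$ gives $\alpha|_Y+dd^c\rho^\sharp\ge\frac\varepsilon2\omega_Y$. Below, $O(1)$ may depend on all these choices, but not on the points considered.

*Step 3: comparison on the boundary of a tube.* Let $\pi$ be the nearest point projection onto $Y$, defined near $Y$. We claim that
$$\rho^\sharp(\pi(x))\le\Psi(x)+O(1)\qquad\text{whenever }\mathrm{dist}(x,Y)=\delta(\pi(x))^2>0.\tag{2.6}$$

Write $y=\pi(x)$ and $\delta=\delta(y)$. Let $B_r$ be the ball of center $x$ and radius $r$ in a chart of a fixed finite atlas. We have $\delta^\kappa\le\delta_1^\kappa\,\mathrm{dist}(y,Z')^N$. Hence, for small $\delta_1$,
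$$B_{\delta^\kappa}\subset D_y,\qquad\mathrm{dist}(x,Z)=\delta^2,\qquad B_Y(y,\delta^{3\kappa})\subset B_{\delta^{2\kappa}}.$$

Up to a bounded error, $S(r)=\sup_{B_r}V$ is a convex increasing function of $\log r$. Since $3\beta/K+(1-1/K)\kappa\le2\kappa$, it follows that
$$KS(\delta^{2\kappa})\le S(\delta^{3\beta})+(K-1)S(\delta^\kappa)+O(1).$$
The gradient bound (2.4) gives $S(\delta^{3\beta})\le V(x)+O(1)$. The inequality $V\le\widetilde V$ gives $S(\delta^\kappa)\le\widetilde V(y)+O(1)$. By (2.5), therefore,
$$\sup_{B_Y(y,\delta^{3\kappa})}\rho\le KS(\delta^{2\kappa})-(K-1)\widetilde V(y)+O(1)\le V(x)+O(1).$$
Lemma 2.3 with $r=\delta^{3\kappa}$ now yields $\rho_l(y)\le V(x)-6d\kappa L(y)+O(1)$, that is,
$$\rho^\sharp(y)\le V(x)+\tfrac\sigma2L(y)+O(1).$$
On the other hand, $V\le0$ and (2.4) imply
$$\Psi(x)\ge V(x)+2t\beta l\,L(y)-O(1)\ge V(x)+\tfrac\sigma2L(y)-O(1).$$
This proves (2.6).

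*Step 4: extension and gluing.* For $j=1,2$ let $T_j=\{x\,;\ \mathrm{dist}(x,Y)<j\,\delta(\pi(x))^2\}$. Cover $Y$ by finitely many polydiscs $U_a$, with coordinates $(z',z'')$ defined near $\overline U_a$ in which $Y=\{z''=0\}$. Let $\pi_a(z',z'')=(z',0)$. Choose smooth functions $\chi_a\le0$, equal to $-1$ near $X\setminus U_a$, such that the interiors of the sets $\{\chi_a=0\}$ cover $Y$. Put
$$R_a=\rho^\sharp\circ\pi_a+C_1|z''|^2+\varepsilon'\chi_a.$$
Then
$$\alpha+dd^cR_a\ge\alpha-\pi_a^*\alpha+\tfrac\varepsilon2\pi_a^*\omega_Y+C_1dd^c|z''|^2+\varepsilon'dd^c\chi_a.$$
For $C_1$ large and $\varepsilon'>0$ small, the right side is positive definite near $Y\cap\overline U_a$.

Let $x\in T_2\cap U_a$ and $y=\pi(x)$. The point $\pi_a(x)$ lies within $C\delta(y)^2$ of $y$. The functions $e^{l\rho_l}$ and $e^{l\chi}$ are Lipschitz, and are at least $\delta(y)/\delta_1$ at $y$. For small $\delta_1$ we thus have
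$$|R_a(x)-\varepsilon'\chi_a(x)-\rho^\sharp(y)|\le\varepsilon'/3.$$
Hence the index $a$ does not contribute to $R(x)=\max_{U_a\ni x}R_a(x)$ near $\partial U_a$. So $R$ is continuous on $T_2$, equals $\rho^\sharp\circ\pi+O(1)$, and satisfies $\alpha+dd^cR\ge c_2\omega$ for some $c_2>0$.

The boundary of $T_1$ consists of points as in (2.6), and of points of the closed set $Y_0=\{\delta=0\}\subsetneq Y$. For $C_2$ large, define
$$u=\max(\Psi,R-C_2)\ \text{ on }T_1,\qquad u=\Psi\ \text{ elsewhere}.$$
By (2.6), $u=\Psi$ near $\partial T_1\setminus Y_0$. Thus $\alpha+dd^cu\ge\min(\eta,c_2)\,\omega$ on $X\setminus Y_0$. As $u$ is bounded above, it extends across the closed pluripolar set $Y_0$ with the same inequality. It is finite on $Y\setminus Y_0$, which is the desired contradiction. $\square$

The next standard lemma removes the assumptions on $Y$.

**(2.7) Lemma.** *Every irreducible component $Y$ of $E_{nK}(\alpha)$ has positive dimension. There is a modification $\mu:\widehat X\to X$, biholomorphic over the generic point of $Y$, such that the strict transform $\widehat Y$ is a smooth Kähler component of $E_{nK}(\mu^*\alpha)$.*

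*Proof.* An isolated pole of $\psi_0$ can be removed by taking the maximum with $C|z|^2-C'$ on a small ball. So $\dim Y>0$.

As a subvariety of $X$, the space $Y$ is in the class $\mathcal C$. By Hironaka's theorems, its strict transform becomes smooth and Kähler after finitely many blow-ups with smooth centers avoiding its generic point. Kähler currents push forward to Kähler currents. They also pull back to Kähler currents, after adding small logarithmic poles along the exceptional divisors. Hence the ample loci of $\alpha$ and $\mu^*\alpha$ correspond outside these divisors, and $\widehat Y$ is a component of $E_{nK}(\mu^*\alpha)$. $\square$

*Proof of Theorem 2.1.* If $Y\not\subset E_{nK}(\alpha)$, the choice $v=\psi_0$ shows that its restricted volume is positive. If $Y$ is a component of $E_{nK}(\alpha)$, apply Proposition 2.2 to $\widehat Y\subset\widehat X$, with a hermitian form $\widehat\omega\ge\mu^*\omega$. By (a), each integral in the definition of $\langle\alpha^d\rangle_{X|Y}$ is at most $m(\eta)$, which tends to $0$. $\square$

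## 3. Optimality of the main theorem

### 3.1. The rate of growth

Let $X$ be the blow-up of $\mathbb P^n$, $n\ge2$, at $0\in\mathbb C^n$, with exceptional divisor $E$ and hyperplane class $H$. The forms $\theta'=dd^c\log(1+|z|^2)$ and $\theta''=dd^c\log|z|^2$ extend from $\mathbb C^n\setminus\{0\}$ to smooth semipositive forms on $X$, and $\omega=\theta'+\theta''$ is Kähler.

The toric Euler sequence presents $T_X$ as a quotient of $\mathcal O(H)\oplus\mathcal O(E)\oplus\mathcal O(H-E)^{\oplus n}$. The summands carry metrics of curvature $\theta'$, $\theta'-\theta''$ and $\theta''$, all $\ge-\omega$. The quotient metric $h$ therefore satisfies (1.3) with $A=1$. Take
$$\alpha=2\theta'-\theta'',\qquad f=0,\qquad\psi_0=\frac32\log\frac{|z|^2}{1+|z|^2}.$$
Then $\alpha+dd^c\psi_0\ge\frac12\omega$, so $B=2$.

If $v\le0$ is $\alpha$-psh, the function $v+\log\big((1+|z|^2)^2/|z|^2\big)$ is psh on $\mathbb C^n\setminus\{0\}$. It extends across $0$, so it is at most $\log4$ on the unit ball. It follows that
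$$\varphi=\log\frac{4|z|^2}{(1+|z|^2)^2}\ \text{ for }|z|\le1,\qquad\varphi=0\ \text{ elsewhere},$$
since this function is itself $\alpha$-psh.

Near $E$, the three quantities $|\nabla\varphi|^2$, $|\nabla^2\varphi|$ and $e^{B(\varphi-\psi_0)}$ are all comparable to $\mathrm{dist}(\cdot,E)^{-2}$. Thus both bounds of Theorem 1.4 are attained up to constant factors. Moreover $\varphi$ is not $C^2$ along $|z|=1$.

### 3.2. The locus of regularity

*Proof of Theorem 1.5.* One implication is Theorem 1.4. Conversely, assume that all envelopes of smooth functions are $C^{1,1}$ near a point $p$. Let $u=P_\alpha(0)$, and take coordinates $z$ centered at $p$.

Let $\nu=\nu(\psi_0,p)$ be the Lelong number of $\psi_0$ at $p$. For a cut-off function $\vartheta$ equal to $1$ near $p$ and a small $a>0$, the function $\psi_1=\psi_0+a\vartheta\log|z|$ is $\alpha$-psh. Put $c=2/(\nu+a)$ and
$$u'=c^{-1}\log\big(e^{cu}+e^{c\psi_1}\big).$$
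This function is $\alpha$-psh. Near $p$, the difference $u'-u$ is comparable to $e^{c\psi_1}$, which is $O(|z|^2)$. Since $u$ is $C^{1,1}$ there, we can find $f\in C^\infty(X)$ with $f\ge u'$ and $f(p)=u(p)$. Then $v=P_\alpha(f)$ satisfies
$$v\ge u'\ge u,\qquad v(p)=u(p).$$

Take a small closed ball $\overline D$ centered at $p$, near which $u$ and $v$ are $C^{1,1}$ and the Lelong numbers of $\psi_0$ are less than $\nu+a$. Suppose that $v(x)=u(x)$ at some $x\in\partial D$. Then $x$ is a minimum of $v-u$, and so
$$e^{c\psi_1}\le C(v-u)\le C'|z-x|^2\qquad\text{near }x.$$
This forces $\nu(\psi_0,x)\ge2/c=\nu+a$, which is excluded. Hence $v>u$ on $\partial D$.

For small $\varepsilon>0$, the function
$$w=\max\big(v,\ u+\varepsilon(1+|z|^2)\big)\ \text{ on }D,\qquad w=v\ \text{ on }X\setminus D$$
is therefore $\alpha$-psh. Near $p$ it is continuous and satisfies $\alpha+dd^cw\ge\varepsilon\,dd^c|z|^2$.

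Suppose that $p$ lies on a component $Y$ of $E_{nK}(\alpha)$, and take $\mu$ as in Lemma 2.7. On a nonempty open subset of $\widehat Y$, the function $w\circ\mu$ is bounded and strictly $\mu^*\alpha$-psh. It thus has positive mass on $\widehat Y$. By (a), this mass is a lower bound for all the $m(\eta)$, contradicting Proposition 2.2. $\square$

## 4. The Dirichlet problem and geodesics in big classes

Let $\alpha$ be big, and let $\Sigma\subset\mathbb C^k$ be a bounded domain with smooth boundary. We also write $\alpha$ for its pull-back to $\Sigma\times X$. Given a continuous function $f$ on $\partial\Sigma\times X$, let $\Phi$ be the supremum of the $\alpha$-psh functions on $\Sigma\times X$ whose upper limit at every boundary point is at most $f$.

**(4.1) Theorem.** *Assume that the slices $f(\zeta,\cdot)$ satisfy (1.6) with a common constant $M\ge1$. Let $\psi_0\le f$ be as in Theorem 1.4. Then every slice $\Phi(\zeta,\cdot)$, $\zeta\in\Sigma$, is locally $C^{1,1}$ on $X\setminus Z_0$ and satisfies the estimates of Theorem 1.4, with constants independent of $\zeta$.*

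*Proof.* Extend $f$ harmonically in $\zeta$. The extension is continuous on $\overline\Sigma\times X$. Its slices are averages of the boundary slices, so they satisfy (1.6). By the maximum principle in $\zeta$, the function $\Phi$ is the envelope of the $\alpha$-psh functions below this extension. In particular it is $\alpha$-psh, and $\psi_0\le\Phi\le f$.

Define $u(\zeta,x)$ from the slice $\Phi(\zeta,\cdot)$ as in section 1. The same arguments show that $\Phi\le u\le f$, and that $u$ is jointly upper semicontinuous on $\Sigma\times(X\setminus Z_0)$.

Let $Q$ touch $u$ from above, and suppose that $\alpha+dd^cQ$ is negative at the contact point in the direction of a line $(\zeta(t),x(t))$. The function
$$G(t)=B\big(Q(\zeta(t),x(t))-\psi_0(x(t))\big)$$
satisfies the hypotheses of Lemma 1.9, where $x'(0)=0$ was allowed. Restricting $\Phi$ to the curves $(\zeta(t),y(t))$ and $(\zeta(t),z(t))$ gives the same contradiction as before.

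Hence $u$ extends to a competitor, and $u=\Phi$. Each slice then satisfies (1.14), from which the estimates were deduced. $\square$

Take for $\Sigma$ an annulus, with data $f_0,f_1$ on its two boundary circles. Then $\Phi$ is the weak geodesic joining $P_\alpha(f_0)$ to $P_\alpha(f_1)$.

**(4.2) Corollary.** *Let $\{\alpha\}$ be a big class and $f_0,f_1\in C^{1,1}(X)$. The weak geodesic $(\varphi_t)_{0\le t\le1}$ joining $P_\alpha(f_0)$ to $P_\alpha(f_1)$ is bounded in $C^{1,1}$ on every compact subset of $\mathrm{Amp}(\alpha)$, uniformly in $t$.*

Spatial estimates of this kind appear in [BD12, §4] for the complex Hessian in Kähler classes, and in [Ber14] for the real Hessian on polarized manifolds. Under stronger assumptions on the endpoints, [CTW17] and [CM21] obtain regularity jointly in $(t,x)$, in Kähler classes and in nef and big classes respectively. Our argument gives no bound on second derivatives involving $t$.

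## References

[BT76] Bedford, E., Taylor, B.A.: *The Dirichlet problem for a complex Monge–Ampère equation*; Invent. Math. **37** (1976).

[Ber09] Berman, R.: *Bergman kernels and equilibrium measures for line bundles over projective manifolds*; Amer. J. Math. **131** (2009).

[Ber14] Berman, R.: *On the optimal regularity of weak geodesics in the space of metrics on a polarized manifold*; arXiv:1405.6482.

[BD12] Berman, R., Demailly, J.-P.: *Regularity of plurisubharmonic upper envelopes in big cohomology classes*; Progr. Math. **296** (2012), arXiv:0905.1246.

[Bło09] Błocki, Z.: *A gradient estimate in the Calabi–Yau theorem*; Math. Ann. **344** (2009).

[Bou02] Boucksom, S.: *On the volume of a line bundle*; Internat. J. Math. **13** (2002).

[Bou04] Boucksom, S.: *Divisorial Zariski decompositions on compact complex manifolds*; Ann. Sci. École Norm. Sup. **37** (2004).

[BEGZ10] Boucksom, S., Eyssidieux, P., Guedj, V., Zeriahi, A.: *Monge–Ampère equations in big cohomology classes*; Acta Math. **205** (2010).

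[CM21] Chu, J., McCleerey, N.: *$C^{1,1}$ regularity of geodesics of singular Kähler metrics*; J. London Math. Soc. **104** (2021).

[CTW17] Chu, J., Tosatti, V., Weinkove, B.: *On the $C^{1,1}$ regularity of geodesics in the space of Kähler metrics*; Ann. PDE **3** (2017).

[CTW18] Chu, J., Tosatti, V., Weinkove, B.: *$C^{1,1}$ regularity for degenerate complex Monge–Ampère equations and geodesic rays*; Comm. Partial Differential Equations **43** (2018).

[CZ19] Chu, J., Zhou, B.: *Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds*; Sci. China Math. **62** (2019).

[CT15] Collins, T., Tosatti, V.: *Kähler currents and null loci*; Invent. Math. **202** (2015).

[CT22] Collins, T., Tosatti, V.: *Restricted volumes on Kähler manifolds*; Ann. Fac. Sci. Toulouse Math. **31** (2022).

[DDL21] Darvas, T., Di Nezza, E., Lu, C.H.: *The metric geometry of singularity types*; J. reine angew. Math. **771** (2021).

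[Dem92] Demailly, J.-P.: *Regularization of closed positive currents and intersection theory*; J. Algebraic Geom. **1** (1992).

[Dem94] Demailly, J.-P.: *Regularization of closed positive currents of type (1,1) by the flow of a Chern connection*; Aspects of Math. **E26**, Vieweg (1994).

[DP04] Demailly, J.-P., Păun, M.: *Numerical characterization of the Kähler cone of a compact Kähler manifold*; Ann. of Math. **159** (2004).

[DT24] Di Nezza, E., Trapani, S.: *The regularity of envelopes*; Ann. Sci. École Norm. Sup. **57** (2024), arXiv:2110.14314.

[ELMNP09] Ein, L., Lazarsfeld, R., Mustaţă, M., Nakamaye, M., Popa, M.: *Restricted volumes and base loci of linear series*; Amer. J. Math. **131** (2009).

[EGZ11] Eyssidieux, P., Guedj, V., Zeriahi, A.: *Viscosity solutions to degenerate complex Monge–Ampère equations*; Comm. Pure Appl. Math. **64** (2011).

[GM26] Guyett, R., Mc Gowan, R.: *Regularity of solutions to complex Monge–Ampère equations in big classes*; arXiv:2611.23094.

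[IL90] Ishii, H., Lions, P.-L.: *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*; J. Differential Equations **83** (1990).

[Tos18] Tosatti, V.: *Regularity of envelopes in Kähler classes*; Math. Res. Lett. **25** (2018).

[Tos26] Tosatti, V.: *Transcendental Morse inequality on Kähler manifolds*; arXiv:2608.30153.

[Tru26] Trusiani, A.: *Smooth Monge–Ampère solutions in big cohomology classes*; arXiv:2612.18955.

[Vu23] Vu, D.-V.: *Derivative of volumes of big cohomology classes*; arXiv preprint (2023).

[WN19] Witt Nyström, D.: *Monotonicity of non-pluripolar Monge–Ampère masses*; Indiana Univ. Math. J. **68** (2019).

[WN24] Witt Nyström, D.: *Deformations of Kähler manifolds to normal bundles and restricted volumes of big classes*; J. Differential Geom. (2024), arXiv:2103.03660.
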